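\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cin}{c_{\rm in}}
\newcommand{\cout}{c_{\rm out}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (#2).\ }
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Non-uniqueness and the critical integrability of radial data\\
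for a mean-field vortex equation with friction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Uniqueness is shown to fail for nonnegative $L^p$ solutions of the unforced mixed-flow Chapman--Rubinstein--Schatzman--E equation. The solutions are bounded at every positive time and satisfy the energy equality. The exponent $p$ is governed by the ratio $H$ of the conservative to the frictional coefficient. For all large $H$ there is a radial, compactly supported initial density in $L^{cH}$ with a continuum of solutions, where $c>0$ is an absolute constant. Conversely, for every $H\ge0$, a radial, compactly supported density in $L^p$ with $p>1+\frac12\sqrt{1+H^2}$ has exactly one solution, with no symmetry imposed on the competitors. Friction therefore makes the critical exponent for radial data finite, and this exponent has exact order $H$. The construction passes an instability through infinitely many rings, each of which has to act before friction spreads it.
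\end{abstract}

\section{Introduction}
This paper is concerned with the Cauchy problem
\begin{subequations}\label{P}
\begin{alignat}{2}
&\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad u=(\alpha I+\beta J)\K\rho&&\qquad\text{in }(0,\infty)\times\R^2,\label{Pa}\\
&\rho(0,\cdot)=\rho_0\ge0&&\qquad\text{in }\R^2,
\end{alignat}
\end{subequations}
where $\alpha>0$, $\beta\in\R$, the matrix $J$ is the rotation by $\pi/2$, and
\[
\K\rho:=K*\rho=\nabla\Delta^{-1}\rho,\qquad K(x):=\frac{x}{2\pi|x|^2}.
\]
The unknown $\rho$ is the density of a large family of vortices of one sign. For $\beta=0$, equation \eqref{Pa} is the model of Chapman, Rubinstein and Schatzman \cite{CRS} and E \cite{E}. Putting $\alpha=0$ instead gives the Euler equation in vorticity form. The general case, called the mixed flow, arises as a mean-field limit of the complex Ginzburg--Landau equation, see \cite{Du,DS}. We refer to $\alpha$ as the friction and to
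\[
H:=|\beta|/\alpha
\]
as the Hall ratio. Up to a change of the time unit and a reflection, $H$ is the only parameter.

Friction has a strong regularising effect. Whatever the size of the data, smooth solutions obey
\begin{equation}\label{univ}
\rho(t,x)\le\frac1{\alpha t}.
\end{equation}
Global solutions for rough data were built on this bound by Lin and Zhang \cite{LZ} and Serfaty and V\'azquez \cite{SV} for $\beta=0$, and by Duerinckx \cite{Du} for all $\beta$. As in Yudovich's theorem \cite{Yu}, solutions that are bounded up to $t=0$ are unique \cite{SV,Du}. Uniqueness beyond the bounded class is the first of the open problems listed in \cite{SV}, and the same gap is recorded for the mixed flow in \cite{Du}. Uniqueness is not expected there for arbitrary measure-valued solutions. The question we address is whether $\rho_0\in L^p$, with $p$ finite, determines a solution that satisfies \eqref{univ}.

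For $\alpha=0$ the answer is now known. Vishik \cite{Vi} obtained non-uniqueness in $L^p$ with an external force, and unforced examples were recently given by Hou, Qin, Song and Zhang \cite{HQSZ}, Choi \cite{Ch} and Coiculescu \cite{Co1,Co2}. The datum in \cite{Ch} belongs to $L^p$ for every finite $p$. We know of no earlier example of non-uniqueness in $L^p$ with $\alpha>0$.

We prove that \eqref{univ} does not restore uniqueness, and we determine how much friction does help in the case of radial data. Let $p_*(H)$ be the critical exponent above which all such data have a unique solution. Then
\begin{equation}\label{order}
cH\le p_*(H)\le1+\tfrac12\sqrt{1+H^2}.
\end{equation}
The upper bound holds for all $H\ge0$ and the lower one for all sufficiently large $H$. We do not decide uniqueness for general data when $H$ is small, in particular when $\beta=0$.

The closest earlier work is \cite{Co1,Co2}, and the architecture of our example is the one introduced there for the Euler equation. The datum is a nest of unstable rings. A finite truncation is perturbed on its innermost ring, and each ring triggers the next one through a non-radial moment. What we add is a cascade that runs on rings which friction is spreading, within a time that yields the optimal order in \eqref{order}, together with the matching uniqueness theorem.

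Section~\ref{SecObst} explains the difficulties. Section~\ref{SecPre} collects notation and standard facts, and Section~\ref{SecMain} contains the precise statements. A single ring is studied without friction in Section~\ref{SecLin}, and with friction and an external field in Section~\ref{SecRing}. The rings are coupled in Section~\ref{SecCasc}. The two bounds in \eqref{order} are proved in Sections~\ref{SecNon} and~\ref{SecUni}.

\section{Obstacles in the analysis of \eqref{P} and their treatment}\label{SecObst}
Let $\beta=1$, so that $\alpha=1/H$. Our $n$-th ring has radius of order $\eps^n$ and density $a^n$, where $\eps<1<a$. Its natural time unit is $a^{-n}$.
\begin{enumerate}[label=(N\arabic*)]
\item A ring keeps its shape for only about $1/\alpha$ of its time units. The signal it receives from its inner neighbour has size $\eps^6$ and needs a time of order $\log(1/\eps)$ to grow. So the scales cannot be separated at will. The largest affordable separation is $\log(1/\eps)\sim1/\alpha$, and it is needed to reach $p\sim H$.

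\item With this choice, the change of a ring caused by friction exceeds the signal by a factor that is exponentially large in $H$. Friction therefore cannot be treated as a source term. We subtract the exact radial evolution, after which friction only perturbs the linearised operator.

\item That perturbation contains a derivative. We combine a semigroup estimate in $\dot H^{-1}$ with a transport estimate in $L^2$, in the manner of Bardos, Guo and Strauss \cite{BGS}. No bounds on derivatives of the perturbed solution are required.

\item A ring that has left the linear regime is no longer under control. We use only its mass, its symmetry, its upper bound and the size of its support. To the larger rings it is then a point mass, up to an explicit error.

\item This error is of the same order $\eps^6$ as the signal and could cancel it. We take $a$ close to $1$, so that neighbouring rings are nearly resonant. The signal transferred during the linear phase then gains a factor $1/(a-1)$ and dominates.

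\item The resonance argument needs a simple leading eigenvalue. We start from an annular patch, whose instability is classical \cite{MT}. As in \cite{CFMS}, we smooth its edges, and as in \cite{Vi}, we restrict to a symmetry class. The derivative of the profile enters the eigenvalue problem as a measure, which we keep close to two point masses.
\end{enumerate}
For uniqueness there is one further point.
\begin{enumerate}[label=(U\arabic*)]
\item The velocity gradient of a radial solution may be of order $1/t$, which is not integrable. We apply the modulated energy method \cite{Se,Du} to the radial solution whose datum is cut off at height $n$. Friction makes the stability constant a power of $n$, and the integrability of $\rho_0$ compensates for it.
\end{enumerate}

\section{Preliminaries}\label{SecPre}
\subsection{Notation}
We identify $\R^2$ with $\CC$, so that $J$ is multiplication by $i$ and $K(x)=1/(2\pi\bar x)$. Polar coordinates are $(r,\vartheta)$. The disc of radius $R$ about the origin is $B_R$, and
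\[
A:=\{1/2<|x|<2\}.
\]
A function or a vector field is called \emph{symmetric} if it is unchanged by the rotation of the plane through $\pi/2$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$ and $C_w$ for weak continuity in time. Until the end of Section~\ref{SecNon}, the letter $C$ and the constants in $O(\cdot)$ are absolute.

\subsection{Fields of symmetric densities}
We use the standard inequalities
\begin{equation}\label{Kest}
\|\K g\|_\infty\le C\|g\|_1^{1/2}\|g\|_\infty^{1/2},\qquad
\|\K g\|_6\le C\|g\|_{3/2},\qquad
\|\K g\|_2\le C_{p,R}\|g\|_p .
\end{equation}
The last one requires $p>1$, $\supp g\subset B_R$ and $\int g=0$. Put
\[
q(g):=\int\bar x^4g\,dx,\qquad e_Q(x):=\frac{Q}{2\pi\bar x^5}\quad\text{for }Q\in\CC .
\]
\begin{Lemma}\label{LemMult}
Let $g\in L^1(\R^2)$ be real and symmetric.
\begin{enumerate}[label=(\arabic*)]
\item If $\supp g\subset\overline{B_R}$ with $R\le1/4$, then $|q(g)|\le R^4\|g\|_1$ and
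\[
\K g=\Big(\int g\Big)K+e_{q(g)}+O\big(R^8\|g\|_1\big)\qquad\text{in }A.
\]
\item If $g=0$ in $B_{1/2}$, then $|\K g(x)|\le C|x|^3\|g\|_1$ for $|x|\le1/4$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Averaging over the four rotations gives $\overline{\K g(x)}=\frac1{2\pi}\int\frac{x^3g(y)}{x^4-y^4}\,dy$. Both claims follow from the geometric series.
\end{proof}

\subsection{Smooth solutions}
For $0\le\rho_0\in C_c^\infty(\R^2)$, problem \eqref{P} has a global smooth solution, and bounded solutions are determined by their initial values \cite[Theorems 1 and 3]{Du}. In particular, rotational symmetries of bounded data persist. Since $\nabla\cdot u=\alpha\rho$, the density along the trajectory that starts at $x$ is
\begin{equation}\label{char}
\frac{\rho_0(x)}{1+\alpha t\rho_0(x)} .
\end{equation}
Let $E(\rho):=-\frac1{4\pi}\iint\log|x-y|\,\rho(x)\rho(y)\,dx\,dy$. Formula \eqref{char} and an integration by parts give, for $1\le p\le\infty$ and $t>0$,
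\begin{equation}\label{good}
\rho(t)\le\frac1{\alpha t},\qquad\|\rho(t)\|_p\le\|\rho_0\|_p,\qquad
E(\rho(t))+\alpha\int_0^t\!\!\int\rho\,|\K\rho|^2=E(\rho_0).
\end{equation}
If $\rho_0$ is radial, a particle that starts at radius $r_0$ is found at time $t$ at the radius $r$ given by
\begin{equation}\label{radial}
r^2=r_0^2+\frac{\alpha t}{\pi}\int_{B_{r_0}}\rho_0 .
\end{equation}

\section{Notion of solution and main results}\label{SecMain}
\begin{Definition}[Solutions to \eqref{P}]\label{DefSol}
A solution to \eqref{P} is a function $0\le\rho\in C_w([0,\infty);L^{3/2}(\R^2))$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $\supp\rho(t)$ stays bounded on bounded time intervals;
\item \eqref{Pa} holds in the sense of distributions, and $\rho(0)=\rho_0$.
\end{enumerate}
\end{Definition}
By \eqref{Kest} the flux $\rho u$ belongs to $L^{6/5}$, so the definition makes sense. Solutions conserve mass.

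\begin{Theorem}[Non-uniqueness for \eqref{P}]\label{ThmNon}
There are absolute constants $c,H_0>0$, with $cH_0>2$, such that the following holds for $H\ge H_0$ and $p:=cH$. There is a radial, compactly supported
\[
0\le\rho_0\in L^p(\R^2)\cap C^\infty(\R^2\setminus\{0\})
\]
for which \eqref{P} has a radial solution and a continuum of solutions that are non-radial at all small positive times. Each of these solutions satisfies \eqref{good}, and is a limit of smooth solutions whose data converge to $\rho_0$ in $L^p$.
\end{Theorem}

\begin{Theorem}[Uniqueness for \eqref{P}]\label{ThmUni}
Let $H\ge0$ and $p>1+\frac12\sqrt{1+H^2}$. Then \eqref{P} has exactly one solution for every radial, compactly supported $0\le\rho_0\in L^p(\R^2)$.
\end{Theorem}

Let $p_*(H)$ be the infimum of those $p>3/2$ for which the conclusion of Theorem~\ref{ThmUni} holds.
\begin{Corollary}
The bounds \eqref{order} hold for $H\ge H_0$. In particular, no finite $p$ gives uniqueness for all $\alpha>0$ and $\beta\in\R$.
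\end{Corollary}

\begin{Remark}
In Theorem~\ref{ThmUni} the competing solutions are not assumed to be radial, or to satisfy \eqref{good}. For the model of \cite{CRS,E} the condition reads $p>3/2$. In Theorem~\ref{ThmNon} the mass of $\rho_0$ can be normalised by a dilation. We have not computed $c$ and $H_0$.
\end{Remark}

\begin{Notation}
In Sections~\ref{SecLin}--\ref{SecNon} we normalise $\beta=1$, so that $\alpha=1/H$, and we write $M:=\alpha I+J$.
\end{Notation}

\section{Linear instability of a ring without friction}\label{SecLin}
Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. For $0<h<1/10$ set
\[
b(r):=\chi\Big(\frac{r-1}h\Big)-\chi\Big(\frac{r-\sqrt2}h\Big),\qquad
\Omega(r):=\frac1{r^2}\int_0^rb(r')\,r'\,dr' .
\]
Then $0\le b\le1$ and $J\K b=\Omega\,Jx$. The Euler equation linearised at $b$ is $\partial_sw=Lw$, where
\[
Lw:=-\nabla\cdot(w\,J\K b+b\,J\K w)=-\Omega\,\partial_\vartheta w+\frac{b'}r\,\partial_\vartheta\Delta^{-1}w .
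\]
For $k\ge1$ let $G_k(r,r'):=\min\{r/r',r'/r\}^k$. We have
\[
\Delta^{-1}\big(W(r)e^{ik\vartheta}\big)=-\frac{e^{ik\vartheta}}{2k}\int G_k(r,r')W(r')\,r'\,dr'.
\]
Writing $db:=b'(r)\,dr$, we obtain
\begin{equation}\label{Ak}
L\Big(\frac{b'}r\,\xi\,e^{ik\vartheta}\Big)=-i\,\frac{b'}r\,(\A_k\xi)\,e^{ik\vartheta},\qquad
\A_k\xi:=k\Omega\xi+\frac12\int G_k(\cdot,r')\,\xi(r')\,db(r') .
\end{equation}

\subsection{The operators $\A_k$ for $db$ close to two point masses}
\begin{Lemma}\label{LemA}
For small $h$, the operators $\A_k$ on $L^2(|db|)$ have the following properties.
\begin{enumerate}[label=(\arabic*)]
\item If $k\ge8$, there is no spectrum in $\{\im z>1/16\}$.
\item If $k=4$, the spectrum in this half-plane is one algebraically simple eigenvalue $i\lambda$, and $\gamma:=\re\lambda\in(1/9,1/7)$.
\item Its eigenfunction $\xi$ satisfies $\int\xi^2\,db\ne0$ and $\int r^j\xi\,db\neq0$ for $j\in\{-4,0,4\}$.
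\end{enumerate}
\end{Lemma}
\begin{proof}
The substitutions $r=1+hz$ and $r=\sqrt2+hz$ identify $L^2(|db|)$ with $L^2(d\chi)\oplus L^2(d\chi)$, and $d\chi$ is a probability measure. The diagonal blocks of $\A_k$ are self-adjoint. For $k\ge8$ the off-diagonal part has norm at most $\frac12\big((1+h)/(\sqrt2-h)\big)^8$, which tends to $1/32$. This proves (1).

As $h\to0$, the function $\Omega$ tends uniformly to $0$ on the inner edge and to $1/4$ on the outer edge. Hence $\A_4$ converges in operator norm. On pairs of functions with mean zero the limit is $\operatorname{diag}(0,1)$. On pairs of constants it is
\[
\begin{pmatrix}1/2&-1/8\\ 1/8&1/2\end{pmatrix}.
\]
The only point of its spectrum in the upper half-plane is the simple eigenvalue $\frac12+\frac i8$, with eigenvector $(1,-i)$. Upper semicontinuity of the spectrum and continuity of Riesz projections give (2), and allow us to choose $\xi\to(1,-i)$. Then $\int\xi^2\,db\to2$ and $\int r^j\xi\,db\to1+2^{j/2}i$, which gives (3).
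\end{proof}
From now on $h$ is fixed, and $\xi$ is normalised by $2\pi\int\xi^2\,db=1$. We extend $\xi$ to $(0,\infty)$ by
\[
\xi=\frac{V}{i\lambda-4\Omega},\qquad V:=\frac12\int G_4(\cdot,r')\xi(r')\,db(r').
\]
The extension is smooth, because $V$ solves the linear equation $V''+V'/r-16V/r^2=-4b'\xi/r$. Let $\phi\in C_c^\infty$ be the product of $\xi(r)e^{-4i\vartheta}$ with a radial cut-off that equals $1$ near $\overline A$ and vanishes in $B_{1/4}$. Set
\[
\varphi:=\frac{b'}r\,\xi\,e^{4i\vartheta},\qquad\ell(w):=\int w\phi\,dx .
\]
Then $L\varphi=\lambda\varphi$, $\ell(\varphi)=1$ and $\ell(\bar\varphi)=q(\bar\varphi)=0$. The radial component of $Je_Q$ is $\re(iQe^{4i\vartheta})/(2\pi r^5)$. Therefore
\begin{equation}\label{inout}
\begin{aligned}
q(\varphi)&=\cout,&\qquad\cout&:=2\pi\int r^4\xi\,db\ne0,\\
\ell(-\nabla b\cdot Je_Q)&=\cin Q,&\cin&:=-\frac i2\int r^{-4}\xi\,db\neq0 .
\end{aligned}
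\end{equation}

\subsection{The semigroup generated by $L$}
Let $X$ be the space of complex symmetric distributions in $H^{-1}(\R^2)$ with mean zero and support in $\overline A$, normed by $\|w\|_X:=\|\K w\|_2$. The functionals $\ell$ and $q$ are bounded on $X$.

We use the following fact \cite[Corollary IV.2.11, Proposition IV.2.12, Theorem V.3.1]{EN}. Let $L$ be a compact perturbation of the generator of a semigroup of at most polynomial growth, and let $\omega>0$. Then the spectrum of $L$ in $\{\re z\ge\omega\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. If $P$ is the associated spectral projection, then $\|e^{sL}(I-P)\|\le\text{const}\cdot e^{\omega s}$ for $s\ge0$.

\begin{Lemma}\label{LemSemi}
We have $\ell\circ L=\lambda\ell$. There is a projection $P$ in $X$ that commutes with $e^{sL}$, is given by $Pw=2\re(\ell(w)\varphi)$ for real $w$, and satisfies
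\[
\|e^{sL}\|\le Ce^{\gamma s},\qquad\|e^{sL}(I-P)\|\le Ce^{s/15}\qquad\text{for }s\ge0 .
\]
\end{Lemma}
\begin{proof}
Only the mode $w=W(r)e^{4i\vartheta}$ contributes to $\ell$. For this mode the symmetry of $G_4$ gives
\[
\ell(Lw)=-2\pi i\int W\,(4\Omega\xi+V)\,r\,dr=\lambda\ell(w).
\]
The operator $-\Omega\partial_\vartheta$ generates a group of compositions with area-preserving maps whose Lipschitz constants are at most $1+C|s|$. The norm of this group in $X$ has the same bound. The remaining part $w\mapsto-\nabla b\cdot J\K w$ of $L$ is bounded from $X$ to $L^2(A)$, and so is compact in $X$. We apply the quoted fact with $\omega=1/15$.

Consider an eigenvalue $z$ with $\re z\ge1/15$. Its generalised eigenspace has finite dimension and is invariant under rotations, so it splits into modes $k\in4\mathbb Z$. The mode $k=0$ does not occur, since $L$ vanishes on it. For $k>0$ the radial factor of $\Delta^{-1}w$ is continuous in $r>0$, and $z+ik\Omega$ has no zeros. By induction along a Jordan chain, each of its members is $b'e^{ik\vartheta}/r$ times a continuous function of $r$. By \eqref{Ak} we obtain a Jordan chain of $-i\A_k$. Lemma~\ref{LemA} leaves only $k=4$, $z=\lambda$ and the multiples of $\varphi$. Negative $k$ follow by complex conjugation. Thus the range of $P$ is spanned by $\varphi$ and $\bar\varphi$, and the claims follow.
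\end{proof}

\section{A ring with friction in a given external field}\label{SecRing}
Let $\delta>0$ be small. We consider a mass $m\in[0,\delta]$ at the origin and times $s\ge0$ with
\begin{equation}\label{budget}
\alpha(1+s)\le\delta .
\end{equation}
The \emph{reference ring} $\varrho^\circ$ is the radial solution of
\[
\partial_s\varrho^\circ+\nabla\cdot\big(\varrho^\circ M(\K\varrho^\circ+mK)\big)=0,\qquad\varrho^\circ(0)=b .
\]
It is given by \eqref{char} and \eqref{radial}, with $m$ added to the enclosed mass. These formulas show that
\begin{equation}\label{ref}
0\le\varrho^\circ\le1,\qquad\supp\varrho^\circ(s)\subset A,\qquad\|\varrho^\circ(s)-b\|_{C^1}\le C\delta .
\end{equation}
Let $I_0$ be a compact time interval on which \eqref{budget} holds. Suppose that on $I_0$ we have a smooth symmetric solution of
\begin{equation}\label{ring}
\partial_s\varrho+\nabla\cdot(\varrho U)=0,\qquad U=M(\K\varrho+mK+e),
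\end{equation}
with $0\le\varrho\le1$, $\supp\varrho\subset A$ and $\int\varrho=\int b$. The external field $e$ is smooth, symmetric, divergence-free and curl-free near $\overline A$. We put
\[
w:=\varrho-\varrho^\circ,\qquad y:=\|w\|_2,\qquad\ell:=\ell(w),\qquad f:=\|e\|_{L^\infty(A)},\qquad\nu:=\tfrac1{12}.
\]
By \eqref{Kest} we have $\|\K w\|_\infty\le Cy^{1/2}$ and $\|w\|_X\le Cy$. Since $J(\K\varrho^\circ+mK)$ is tangential, there is an absolute constant $C_0$ such that
\begin{equation}\label{radvel}
|U\cdot x/|x||\le C_0(\alpha+y^{1/2}+f)\qquad\text{in }A .
\end{equation}

\begin{Lemma}\label{LemRing}
There is an absolute constant $\omega_0>0$ with the following property. Let $\delta+y^{1/2}\le\omega\le\omega_0$ on $I_0$, and measure $s$ from the left endpoint of $I_0$. Then
\begin{subequations}
\begin{align}
y(s)&\le Ce^{(\gamma+C\omega)s}y(0)+C\int_0^se^{(\gamma+C\omega)(s-\tau)}f\,d\tau,\label{Ra}\\
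y(s)&\le Ce^{\nu s}y(0)+C\int_0^se^{\nu(s-\tau)}(|\ell|+f)\,d\tau,\label{Rb}\\
|q(w(s))-\cout\ell(s)|&\le Ce^{\nu s}y(0)+C\int_0^se^{\nu(s-\tau)}(\omega y+f)\,d\tau.\label{Rc}
\end{align}
Moreover, at each time and for each $Q\in\CC$,
\begin{equation}
|\ell'-\lambda\ell-\cin Q|\le C(\delta+y^{1/2})(y+f)+C\|e-e_Q\|_{L^\infty(A)} .\label{Rd}
\end{equation}
\end{subequations}
\end{Lemma}
\begin{proof}
The difference $w$ solves
\begin{equation}\label{weq}
\partial_sw+\nabla\cdot(wU)+\nabla\cdot\big(\varrho^\circ M(\K w+e)\big)=0 .
\end{equation}
We test with $w$. Since $\nabla\cdot U=\alpha\varrho$ in $A$,
\[
\frac12(y^2)'=-\alpha\int\Big(\frac\varrho2+\varrho^\circ\Big)w^2-\int w\,\nabla\varrho^\circ\cdot M(\K w+e),
\]
and \eqref{ref} gives
\begin{equation}\label{L2}
y(s)\le y(0)+C\int_0^s(\|w\|_X+f)\,d\tau .
\end{equation}
Next we rewrite \eqref{weq} as
\begin{equation}\label{Xeq}
\partial_sw=Lw-\nabla\cdot(bJe)-\nabla\cdot F,\qquad F:=w(U-J\K b)+(\varrho^\circ M-bJ)(\K w+e).
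\end{equation}
In $A$ we have $|U-J\K b|\le C(\delta+y^{1/2}+f)$. Therefore
\[
\|\nabla\cdot F\|_X\le\|F\|_2\le C(\delta+y^{1/2})(y+f),\qquad\|\nabla\cdot(bJe)\|_X\le Cf .
\]
Applying $\ell$ to \eqref{Xeq} and using \eqref{inout}, we obtain \eqref{Rd}. Since $q(w)-\cout\ell=q((I-P)w)$, Duhamel's formula and Lemma~\ref{LemSemi} give \eqref{Rc}.

To prove \eqref{Ra}, let $g$ solve $g'=\gamma g+\omega y+f$ with $g(0)=y(0)$. Duhamel's formula gives $\|w\|_X\le Cg$. So the integrand in \eqref{L2} is at most $Cg'$, and $y\le Cg$. Hence $g'\le(\gamma+C\omega)g+f$, which implies \eqref{Ra}.

To prove \eqref{Rb}, let $g$ solve $g'=g/15+\omega y+f+|\ell|$ with $g(0)=y(0)$. Now $\|(I-P)w\|_X\le Cg$, so $\|w\|_X\le C(g+|\ell|)$. Again \eqref{L2} gives $y\le Cg$. If $1/15+C\omega_0\le\nu$, then $g'\le\nu g+f+|\ell|$, which implies \eqref{Rb}.
\end{proof}

\section{Propagation of the instability through finitely many rings}\label{SecCasc}
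\subsection{Parameters and initial data}
For a small $\eta>0$ we define
\begin{equation}\label{par}
\begin{gathered}
\sigma:=\eta^2,\qquad\delta:=\eta^5,\qquad a:=\frac1{1-\sigma}\le2,\qquad\eps:=\exp\Big(-\frac{\sigma\delta}{120\,\alpha}\Big),\\
\Lambda:=60\log\frac1\eps,\qquad\zeta:=\frac{\eps^6}\eta,\qquad\kappa:=\eps^{6-\sigma}.
\end{gathered}
\end{equation}
In particular, $\alpha\Lambda/\sigma=\delta/2$.
\begin{Notation}
We choose a large absolute constant $D$ first, then $\eta$ small in terms of $D$, and finally $\alpha_0$ small in terms of $D$ and $\eta$. We assume $\alpha\le\alpha_0$, which makes both $\eps$ and $\eps/\alpha$ as small as we wish. The constants $C$ depend neither on $D,\eta,\alpha$ nor on the number of rings.
\end{Notation}
Let $b_\zeta:=b\big(\sqrt{r^2+\zeta\cos4\vartheta}\big)$ in $A$ and $b_\zeta:=0$ elsewhere. This function is smooth and symmetric, takes values in $[0,1]$, and has the same integral as $b$. Both functions are supported in $\{0.8\le r\le1.6\}$. We have $b_\zeta-b=\zeta\frac{b'}{2r}\cos4\vartheta+O(\zeta^2)$ and $\int\xi\,db\ne0$. So, for $D$ large,
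\begin{equation}\label{seed}
|\ell(b_\zeta-b)|\ge\zeta/D,\qquad\|b_\zeta-b\|_2\le D\zeta .
\end{equation}
For $N\ge1$ let $\rho^N$ be the smooth solution to \eqref{P} with the datum
\begin{equation}\label{dataN}
\rho^N_0(x):=\sum_{k=0}^{N-1}a^kb(x/\eps^k)+a^Nb_\zeta(x/\eps^N).
\end{equation}
\emph{Ring $k$} is the solution $\rho_k$ of the continuity equation with the velocity of $\rho^N$ that starts from the $k$-th summand. It is symmetric and keeps its mass. Since the divergence of the velocity is nonnegative, $0\le\rho_k\le a^k$. We introduce the \emph{units of ring $k$} by
\[
\rho_k(t,x)=a^k\varrho_k(a^kt,x/\eps^k).
\]
This change of variables leaves \eqref{Pa} invariant. Let $\varrho_k^\circ$ be the reference ring with the central mass
\[
m_k:=\|b\|_1\sum_{k<j\le N}(a\eps^2)^{j-k}\le\delta .
\]
Suppose that, in these units, ring $k$ lies in $A$ and the other rings stay away from $\overline A$. Then $\varrho_k$ solves \eqref{ring}, where $m_kK+e$ is the field $\K$ of the other rings. We denote the corresponding quantities of Section~\ref{SecRing} by $w_k,y_k,\ell_k,f_k$.

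\begin{Definition}\label{DefAct}
Ring $n\in\{0,\dots,N\}$ is \emph{triggered} at time $t$ if at this time:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $a^{n+1}t\le\Lambda/\sigma$, and $\supp\rho_k\subset B_{2\eps^{n+1}}$ for $k>n$;
\item\label{T2} for $k\le n$, the radius of each particle of ring $k$, in the units of that ring, differs from its initial value by at most $2C_0\alpha a^kt$;
\item\label{T3} $|\ell_n|\ge\zeta/D$ and $y_n\le D\zeta$;
\item\label{T4} $y_k\le\eps^6\kappa^{n-k}$ for $k<n$.
\end{enumerate}
\end{Definition}
By \eqref{seed}, ring $N$ is triggered at time $0$.

\subsection{Passage from one ring to the next}
\begin{Lemma}\label{LemStage}
The constants $D,\eta,\alpha_0$ can be chosen so that the following holds. If ring $n$ is triggered at time $t_n$, then there is a time $t_{n-1}>t_n$ with $a^nt_{n-1}\le\Lambda/\sigma$ at which
\[
|\ell_n|=\eta,\qquad\supp\rho_k\subset B_{\eps^n/4}\quad\text{for }k>n .
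\]
If $n\ge1$, then ring $n-1$ is triggered at time $t_{n-1}$.
\end{Lemma}
\begin{proof}
We regard all quantities as functions of $s:=a^n(t-t_n)$, and abbreviate $\ell:=\ell_n$. The rings $k>n$ form the \emph{core}. Let $R(s)$ be the largest distance of its support from the origin, in the units of ring $n$. Put
\[
Y:=\max_{k<n}\kappa^{k-n+1}y_k,\qquad Z:=y_n+\eps^6(1+s)^4,\qquad\mu_j:=\gamma\Big(1-\frac{j\sigma}4\Big)\quad\text{for }j=1,2,3 .
\]
Here $R:=0$ if $n=N$, and $Y:=0$ if $n=0$. Note that $\mu_1>\mu_2>\mu_3>1/10>\nu$.

Let $S\le\Lambda$ be the largest number such that, for $0\le\tau\le s\le S$,
\begin{subequations}\label{B}
\begin{align}
&\supp\varrho_k\subset\{0.6\le r\le1.8\}\ \text{ for }k\le n,\qquad R\le\eps^{1/2},\label{B1}\\
&y_n\le\eta^{1/2},\qquad Y\le\eps^5|\ell|,\label{B2}\\
&|\ell(\tau)|\le4e^{-\mu_1(s-\tau)}|\ell(s)|,\label{B3}\\
&|\ell|\le\eta.\label{B4}
\end{align}
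\end{subequations}
By Definition~\ref{DefAct} these conditions hold strictly at $s=0$, so $S>0$. In Steps 1--4 we work on $[0,S]$. For $k\le n$, condition \ref{T1} gives
\begin{equation}\label{age}
a^kt\le a^nt_n+\Lambda\le(1-\sigma)\Lambda/\sigma+\Lambda=\Lambda/\sigma .
\end{equation}
Hence \eqref{budget} holds for all these rings. Lemma~\ref{LemRing} applies to ring $n$ with $\omega=2\eta^{1/4}$, and to the rings $k<n$ with $\omega=2\delta$.

\step1{The core and the external fields}
We first use the units of ring $n$. By \eqref{Kest}, a ring $j>n$ generates a velocity of size at most $C(a\eps)^{j-n}$. By Lemma~\ref{LemMult}(2), a ring $j\le n$ generates in $\overline{B_{\eps^{1/2}}}$ a velocity of size at most $C\eps^{2(n-j)}\eps^{3/2}$. The particles of the core therefore move with speed at most $C\eps$, and
\begin{equation}\label{core}
R(s)\le C\eps(1+s)\le\tfrac12\eps^{1/2}.
\end{equation}
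Now we use the units of a ring $k\le n$ and evaluate the fields in $A$. A reference ring $j<k$ generates no field there, and a reference ring with $k<j\le n$ acts as a point mass. The core has mass at most $C(a\eps^2)^{n+1-k}$ and radius $\eps^{n-k}R$. The point-mass fields of all inner rings add up to $m_kK$. Applying Lemma~\ref{LemMult} to the functions $w_j$ and to the core, we find
\begin{equation}\label{fk}
f_k\le C\sum_{j<k}\eps^{2(k-j)}y_j+C\sum_{k<j\le n}(2\eps^6)^{j-k}y_j+C(2\eps^6)^{n+1-k}(1+s)^4 .
\end{equation}
For the field $e$ acting on ring $n-1$ we also keep the leading term:
\begin{equation}\label{lead}
\|e-e_Q\|_{L^\infty(A)}\le C\eps^2Y+C\eps^{10}Z,\qquad Q:=a\eps^6q(w_n).
\end{equation}

\step2{Growth of ring $n$}
By \eqref{fk} and \eqref{B2}, we have $f_n\le C\eps^6(1+s)^4+C\eps^7|\ell|$. By \eqref{B3} and \ref{T3},
\begin{equation}\label{low}
\zeta e^{\mu_1s}\le4D|\ell(s)|,\qquad\text{and so}\qquad\eps^6e^{\mu_1s}\le4D\eta|\ell(s)|\le|\ell(s)|.
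\end{equation}
With \eqref{B4} this gives
\begin{equation}\label{Sup}
e^{\mu_1S}<\eps^{-6},\qquad\text{in particular}\qquad S<\Lambda .
\end{equation}
From \eqref{Rb}, \ref{T3}, \eqref{B3} and \eqref{low} we obtain
\begin{equation}\label{Zest}
Z\le C|\ell|+CD\zeta e^{\nu s}\le CD^2|\ell|,\qquad f_n\le C\big(D\eta e^{-s/20}+\eps^7\big)|\ell| .
\end{equation}
In particular, $y_n\le CD^2\eta\le\frac12\eta^{1/2}$. We insert \eqref{Zest} in \eqref{Rd} with $Q=0$:
\[
|\ell'/\ell-\lambda|\le CD^3\big(\delta+|\ell|^{1/2}+\eta e^{-s/20}\big).
\]
By \eqref{B3} and \eqref{B4}, $\int_0^S|\ell|^{1/2}\le C\eta^{1/2}$. For $\eta$ small in terms of $D$, and with a continuous branch of the logarithm, it follows that
\begin{equation}\label{phase}
\Big|\log\frac{\ell(s)}{\ell(\tau)}-\lambda(s-\tau)\Big|\le\eta^{1/4}+\eta^4(s-\tau)\qquad\text{for }0\le\tau\le s\le S .
\end{equation}
Since $\eta^4\le\gamma\sigma/4$, inequality \eqref{B3} holds with $2$ in place of $4$.

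\step3{The outer rings}
Let $k<n$. The time of ring $k$ advances at the rate $a^{k-n}\le1-\sigma$ relative to $s$, and $(1-\sigma)(\gamma+C\delta)\le\mu_3$. Hence \eqref{Ra} and \ref{T4} give
\begin{equation}\label{yk}
\kappa^{k-n+1}y_k(s)\le C\eps^6\kappa\,e^{\mu_3s}+C\int_0^se^{\mu_3(s-\tau)}\kappa^{k-n+1}f_k\,d\tau .
\end{equation}
Since $\eps^6/\kappa=\eps^\sigma$, estimate \eqref{fk} implies
\begin{equation}\label{fkw}
\kappa^{k-n+1}f_k\le C\eps^\sigma Y+C(2\eps^\sigma)^{n-1-k}\eps^6Z .
\end{equation}
We take the maximum over $k$ and apply Gr\"onwall's inequality, using $C\eps^\sigma\le\mu_2-\mu_3$. This yields
\[
Y(s)\le C\E(s)+C\eps^6\int_0^se^{\mu_2(s-\tau)}Z\,d\tau,\qquad\text{where}\quad\E(s):=\eps^6\kappa\,e^{\mu_2s}.
\]
We have $D\zeta\le\kappa$ and $\mu_1-\mu_2=\gamma\sigma/4$. So the first inequality in \eqref{Zest}, together with \eqref{B3}, gives
\begin{equation}\label{Yest}
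Y+\eps^6Z\le C\sigma^{-1}\eps^6|\ell|+C\E .
\end{equation}
The constant here does not depend on $D$. By \eqref{low}, \eqref{Sup} and $\mu_2/\mu_1\le1-\sigma/4$,
\begin{equation}\label{Eest}
\E\le\kappa|\ell|,\qquad\E\le\eps^6\kappa\,\eps^{-6+3\sigma/2}=\eps^{6+\sigma/2}.
\end{equation}
In particular, $Y\le\frac12\eps^5|\ell|$.

\step4{The supports and the end of the stage}
For $k<n$ we have $y_k^{1/2}+f_k\le C\eps^2\le\alpha$. By \eqref{radvel}, these rings keep the property \ref{T2}. By \eqref{age}, the radii of their particles have changed by at most $C_0\delta$. For ring $n$, estimates \eqref{radvel} and \eqref{Zest} bound the change by
\[
C_0\delta+C_0\int_0^S(y_n^{1/2}+f_n)\,ds\le C_0\delta+CD\eta^{1/2}\le\frac1{10}.
\]
So $\supp\varrho_k\subset\{0.7\le r\le1.7\}$ for all $k\le n$.

We have now improved \eqref{B1}--\eqref{B3} strictly and shown that $S<\Lambda$. Since $S$ is maximal, $|\ell(S)|=\eta$. We set $t_{n-1}:=t_n+a^{-n}S$. By \eqref{age} and \eqref{core}, this time has the first properties claimed. Since $|\ell(0)|\le CD\zeta$, estimate \eqref{phase} also shows that
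\begin{equation}\label{Slow}
S\ge\log(1/\eps).
\end{equation}

\step5{Upper bounds at time $t_{n-1}$}
Let $n\ge1$. Conditions \ref{T1} and \ref{T2} for ring $n-1$ follow from \eqref{age}, \eqref{core} and Step 4. By \eqref{Yest} and \eqref{Eest},
\begin{equation}\label{up}
y_{n-1}(S)\le C\sigma^{-1}\eps^6\eta+C\eps^{6+\sigma/2}\le C\zeta .
\end{equation}
For $k\le n-2$, the right-hand side of \eqref{fkw} is at most $C\eps^\sigma(Y+\eps^6Z)$. We insert \eqref{Yest} in \eqref{yk} and use \eqref{B3} and \eqref{Eest}:
\[
\kappa^{k-n+1}y_k(S)\le C\eps^{6+\sigma/2}+C\sigma^{-2}\eps^{6+\sigma}\le\eps^6 .
\]
This is \ref{T4} for ring $n-1$.

\step6{The resonant transfer}
We apply \eqref{Rd} to ring $n-1$, with $Q$ from \eqref{lead}. In the variable $s$ the result is
\[
\big|\ell_{n-1}'-(1-\sigma)\lambda\ell_{n-1}-\cin\eps^6q(w_n)\big|\le C\delta(Y+\eps^6Z).
\]
By \eqref{Rc}, \eqref{B3} and the bounds of Step 2,
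\[
|q(w_n)-\cout\ell|\le C\eta^{1/4}|\ell|+CD\zeta(1+s)e^{\nu s}.
\]
We combine these two estimates with \eqref{Yest}, noting that $\delta/\sigma=\eta^3$:
\[
\big|\ell_{n-1}'-(1-\sigma)\lambda\ell_{n-1}-\cin\cout\eps^6\ell\big|\le C\eta^{1/4}\eps^6|\ell|+C\E .
\]
By \ref{T4} we have $|\ell_{n-1}(0)|\le C\E(0)$. Variation of constants, \eqref{B3} and \eqref{Eest} now give
\[
\ell_{n-1}(S)=\cin\cout\eps^6\int_0^Se^{(1-\sigma)\lambda\tau}\ell(S-\tau)\,d\tau+O\big(\eta^{1/4}\zeta\big)+O\big(\sigma^{-1}\eps^{6+\sigma/2}\big).
\]
By \eqref{phase}, the integral differs from $\ell(S)\int_0^Se^{-\sigma\lambda\tau}\,d\tau$ by at most
\[
\eta\int_0^\infty e^{-\sigma\gamma\tau}\big(e^{\eta^{1/4}+\eta^4\tau}-1\big)\,d\tau\le C\,\frac{\eta^{5/4}}\sigma .
\]
By \eqref{Slow}, $|e^{-\sigma\lambda S}|\le\eps^{\sigma\gamma}$. Since $\eps^6\eta/\sigma=\zeta$, we conclude for small $\eps$ that
\begin{equation}\label{down}
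|\ell_{n-1}(S)|=\zeta\Big(\frac{|\cin\cout|}{|\lambda|}+O(\eta^{1/4})\Big)\ge\frac{|\cin\cout|}{2|\lambda|}\,\zeta .
\end{equation}
The constants in \eqref{up} and \eqref{down} do not depend on $D$, and $\cin\cout\ne0$ by \eqref{inout}. So $D$ can be fixed at the outset in such a way that \eqref{seed} holds and these two bounds imply \ref{T3} for ring $n-1$.
\end{proof}

\section{Non-uniqueness for \eqref{P} (proof of Theorem \ref{ThmNon})}\label{SecNon}
The following Lemma holds for all $\alpha>0$ and $\beta\in\R$.
\begin{Lemma}\label{LemComp}
Let $3/2<p<\infty$. Let $\rho^N$ be smooth solutions whose data converge to $\rho_0$ in $L^p$, and whose supports are bounded uniformly in $N$ on bounded time intervals. Then a subsequence converges in $C_w([0,T];L^p)$, for every $T$, to a solution to \eqref{P} that satisfies \eqref{good}.
\end{Lemma}
\begin{proof}
By \eqref{good} and \eqref{Kest}, the densities are bounded in $L^p$ and the fluxes in $L^{6/5}$. The Arzel\`a--Ascoli theorem gives the convergent subsequence. For a disc $B$, the operator $\K$ is compact from $L^p(B)$ to $L^6(B)$, and the logarithmic potential is compact from $L^p(B)$ to $C(\overline B)$. So the fields and the potentials converge strongly in these spaces, uniformly on $[0,T]$. This allows us to pass to the limit in \eqref{Pa} and in the energy equality. The two inequalities in \eqref{good} are preserved by weak convergence.
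\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNon}]
Let $\eta$ and $\alpha_0$ be as in Lemma~\ref{LemStage}. Put $c:=\delta/240$ and $H_0:=\max\{1/\alpha_0,3/c\}$.

\step1{The datum}
Let $H=1/\alpha\ge H_0$ and $p=cH$. Since $\log a\le2\sigma$, the choice \eqref{par} gives $p\log a\le\log(1/\eps)$. Hence $a^p\eps^2\le\eps<1$. It follows that
\begin{equation}\label{datum}
\rho_0(x):=\sum_{k=0}^\infty a^kb(x/\eps^k)
\end{equation}
belongs to $L^p$, and that the data \eqref{dataN} converge to $\rho_0$ in $L^p$. As $p>2$, the velocities of the solutions $\rho^N$ are bounded uniformly in $N$. Lemma~\ref{LemComp} provides a limit solution $\rho$. The same argument with $b$ in place of $b_\zeta$ provides a radial solution.

\step2{Loss of radial symmetry}
Ring $N$ is triggered at time $0$. We apply Lemma~\ref{LemStage} for $n=N,N-1,\dots,0$. This gives a time $T_N\le\Lambda/\sigma$ at which $|\ell_0|=\eta$ and all other rings lie in $B_{1/4}$. The function $\phi$ vanishes in $B_{1/4}$, and its integral against any radial function is zero. Therefore
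\[
\Big|\int\rho^N(T_N)\,\phi\,dx\Big|=\eta .
\]
The bound on $T_N$ does not depend on $N$. Along a further subsequence, $T_N\to T_*$ and $|\int\rho(T_*)\phi\,dx|=\eta$. Thus $\rho(T_*)$ is not radial, and $T_*>0$.

If $\rho(t)$ were radial for some $t\in(0,T_*)$, it would remain radial by \eqref{univ} and the uniqueness of bounded solutions. So $\rho(t)$ is non-radial for all $t\in(0,T_*]$. Finally, rotating $\rho$ through an angle $\vartheta_0\in[0,\pi/2)$ preserves the equation and the datum, and multiplies $\int\rho(T_*)\phi\,dx$ by $e^{-4i\vartheta_0}$. These rotations are therefore pairwise distinct solutions, with all the stated properties.
\end{proof}

\section{Uniqueness for \eqref{P} with radial data (proof of Theorem \ref{ThmUni})}\label{SecUni}
In this Section $\alpha>0$ and $\beta\in\R$ are arbitrary, and
\[
M:=\alpha I+\beta J,\qquad\Gamma:=\tfrac12\sqrt{1+H^2}.
\]
The operator norm of $M$ is $2\alpha\Gamma$.
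\begin{Lemma}\label{LemWS}
Let $\rho$ be a solution in the sense of Definition~\ref{DefSol}. Let $\widehat\rho$ be a smooth radial solution with the same mass and with $\widehat\rho(0)\le n$. Then
\[
\|\K(\rho-\widehat\rho)(t)\|_2\le(1+\alpha nt)^\Gamma\,\|\K(\rho-\widehat\rho)(0)\|_2\qquad\text{for }t\ge0 .
\]
\end{Lemma}
\begin{proof}
Put $d:=\rho-\widehat\rho$, $v:=\K d$ and $\widehat u:=M\K\widehat\rho$. Then
\[
\partial_td+\nabla\cdot F=0,\qquad F:=d\,\widehat u+\rho Mv .
\]
Locally uniformly in time we have $v\in L^2\cap L^6$, $\nabla v\in L^{3/2}$ and $F\in L^{6/5}$. We mollify in space, test with the mollified potential of $d$, and pass to the limit. This gives
\[
\frac12\|v(t)\|_2^2-\frac12\|v(0)\|_2^2=-\int_0^t\!\!\int v\cdot F .
\]
Here $\rho\,v\cdot Mv=\alpha\rho|v|^2\ge0$. Since $v$ is a gradient, $d\,v=\nabla\cdot\mathbb T$ with $\mathbb T:=v\otimes v-\frac12|v|^2I$. Hence
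\[
-\int v\cdot F\le\int\nabla\widehat u:\mathbb T .
\]
We write $\nabla\K\widehat\rho=\frac12\widehat\rho\,I+\Sigma$, where $\Sigma$ is symmetric and trace-free. Since $\widehat\rho$ is radial, the eigenvalues of $\Sigma(x)$ are
\[
\pm\frac12\Big(\widehat\rho(x)-\frac1{\pi|x|^2}\int_{B_{|x|}}\widehat\rho\Big).
\]
By \eqref{char}, both terms in the bracket lie between $0$ and $n/(1+\alpha nt)$. Moreover, $M:\mathbb T=0$ and $M\Sigma$ is trace-free. Therefore
\[
\nabla\widehat u:\mathbb T=v\cdot M\Sigma v\le\frac{\Gamma\alpha n}{1+\alpha nt}\,|v|^2,
\]
and Gr\"onwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUni}]
We may assume $p<\infty$. Constants may now depend on $\rho_0$ and on the exponents. Existence follows by mollifying $\rho_0$ with radial kernels and applying Lemma~\ref{LemComp}. The supports are controlled by \eqref{radial}.

For uniqueness, choose $p_1>1$ with $p/p_1>1+\Gamma$. We have
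\[
\|(\rho_0-n/2)_+\|_{p_1}\le Cn^{1-p/p_1}.
\]
We take $\min\{\rho_0,n/2\}$, restore the mass by adding a constant on $B_1$, and mollify with a sufficiently narrow radial kernel. For large $n$ this produces smooth radial data $0\le\widehat\rho^{\,n}_0\le n$. They are supported in a fixed disc, have the mass of $\rho_0$, and satisfy $\|\rho_0-\widehat\rho^{\,n}_0\|_{p_1}\le Cn^{1-p/p_1}$. Let $\widehat\rho^{\,n}$ be the corresponding smooth solutions, and let $\rho$ be any solution with the datum $\rho_0$. Lemma~\ref{LemWS} and \eqref{Kest} give, for each $t$,
\[
\|\K(\rho-\widehat\rho^{\,n})(t)\|_2\le C(1+\alpha nt)^\Gamma n^{1-p/p_1}\to0\qquad\text{as }n\to\infty .
\]
The sequence $\widehat\rho^{\,n}$ depends only on $\rho_0$. Hence $\rho$ is unique.
\end{proof}

\begin{Example}[Power singularities]
Consider radial, compactly supported data with $0\le\rho_0(x)\le\text{const}\cdot|x|^{-\theta}$. By Theorem~\ref{ThmUni}, the solution is unique if
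\[
\theta<\frac4{2+\sqrt{1+H^2}} .
\]
For $H\ge H_0$, the datum \eqref{datum} satisfies such a bound with $\theta=1/(cH)$, because $a^{cH}\le1/\eps$. So the strength of the singularity at which uniqueness is lost has exact order $\alpha/|\beta|$ as $\alpha/|\beta|\to0$.
\end{Example}

\end{document}
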